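\documentclass[a4paper,12pt]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath}

\newcommand{\mC}{\mathbb{C}}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mT}{\mathbb{T}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\te}{\theta}
\newcommand{\pet}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\osc}{\operatorname{osc}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Proof}{\noindent{\bf Proof:} }
\newcommand{\QED}{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remarks}[theorem]{Remarks}

\title{A Global Eliasson's Theorem in Any Number of Frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study discrete, one-dimensional Schr\"odinger operators with smooth or real analytic potentials of arbitrary size and any number of Diophantine frequencies. We prove that if, in some interval, the Lyapunov exponent vanishes on the spectrum and the integrated density of states is H\"older continuous, then the cocycle is reducible to constant coefficients at almost every energy of the spectrum in that interval. This follows from a multi-frequency version of the Avila--Krikorian dichotomy, valid when the finite-volume fluctuations are at most logarithmic. By duality we obtain Anderson localization for long-range operators on $\mZ^d$. We also show, without smallness assumptions, that a continuous conjugation to a Diophantine unitary constant is as regular as the cocycle. Finally, we characterize the reducible Diophantine energies by the boundedness of the error in the counting of eigenvalues.
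\end{abstract}

\tableofcontents

\section{Introduction. Main results}

Quasi-periodic Schr\"odinger operators with one frequency now have a global theory, which says when the eigenvalue equation admits a Floquet representation whatever the size of the potential. With two or more frequencies, Floquet representations have been obtained by {\sc kam} methods, which require a cocycle close to a constant. The aim of this paper is to replace that requirement by spectral conditions.

We consider the operators
\[
(H_\te x)_n=x_{n+1}+x_{n-1}+V(\te+n\omega)x_n,\qquad n\in\mZ,
\]
where $\te\in\mT^d=\mR^d/\mZ^d$ and the \emph{potential} $V:\mT^d\to\mR$ is smooth, that is, of class $C^\infty$. The \emph{frequency} $\omega$ is always \emph{Diophantine}: for some $c,\tau>0$,
\[
\operatorname{dist}(\langle k,\omega\rangle,\mZ)\ge c|k|^{-\tau},\qquad k\in\mZ^d\setminus\{0\}.
\]
The spectrum $\Sigma$ of $H_\te$ does not depend on $\te$. The equation $H_\te x=Ex$ is described by the \emph{Schr\"odinger cocycle} and its iterates,
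\[
A(E,\te)=\begin{pmatrix}E-V(\te)&-1\\1&0\end{pmatrix},\qquad
A_n(E,\te)=A(E,\te+(n-1)\omega)\cdots A(E,\te).
\]
A cocycle $A$ is \emph{reducible to constant coefficients} if
\begin{equation}\label{eq:conj}
A(\te)B(\te)=B(\te+\omega)Q
\end{equation}
for a constant \emph{Floquet matrix} $Q$ and a continuous, invertible \emph{conjugation} $B$ on $\mT^d$.

Let $N_n(E,\te)$ be the number of eigenvalues $\le E$ of the restriction of $H_\te$ to $[1,n]$. The \emph{integrated density of states} and the \emph{Lyapunov exponent} are
\[
N(E)=\lim_{n\to\infty}\frac{N_n(E,\te)}{n},\qquad
L(E)=\lim_{n\to\infty}\frac1n\int_{\mT^d}\log\|A_n(E,\te)\|\,d\te .
\]

Eliasson \cite{eliasson} proved that almost every energy is reducible when $V$ is analytic and small in terms of $c$ and $\tau$; see \cite{amor} for the discrete case and \cite{ccyz,cai-ge} for differentiable potentials. For $d=1$, Puig \cite{puig} made the smallness condition independent of $c$ and $\tau$, using duality and the localization theorem of Bourgain \& Jitomirskaya \cite{bj}; see also \cite{aj}. Still for $d=1$, Avila \& Krikorian \cite{ak} removed smallness altogether. For almost every $\omega$ they proved that almost every energy either has positive Lyapunov exponent or is reducible. Later developments include \cite{afk,avila-global,avila-arc}.

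These global results rest on continued fraction renormalization or on the quantization of the acceleration, both specific to one frequency. Moreover, as noted in \cite{puig}, examples of Bourgain \cite{bourgain} with point spectrum show that for $d=2$ no smallness condition independent of the frequency can give Eliasson's conclusion. We refer to Fayad \& Krikorian \cite{fk} for a survey. Our main result holds for every $d$ and has no smallness condition.

\begin{theorem}\label{res:main}
Let $\omega\in\mR^d$ be Diophantine, $V:\mT^d\to\mR$ smooth and $I$ an open interval. Assume that $L$ vanishes on $\Sigma\cap I$ and that $N$ is H\"older continuous on $I$, with any exponent. Then, for Lebesgue almost every $E\in\Sigma\cap I$, the Schr\"odinger cocycle is reducible to a constant rotation by a smooth conjugation $B:\mT^d\to SL(2,\mR)$. If $V$ is real analytic, so is $B$.
\end{theorem}

\begin{remarks}\mbox{}
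\begin{enumerate}
\item Both hypotheses hold in Eliasson's perturbative regime, where $N$ is $1/2$-H\"older \cite{amor,ccyz}. Thus these two consequences of smallness can take its place.
\item Nothing is assumed outside $I$, where there may be point spectrum.
\item At these energies the eigenvalue equation has two independent quasi-periodic \emph{Bloch waves} $x_n=e^{2\pi\ii n\xi}h(\te+n\omega)$, with $h$ as regular as $V$.
\end{enumerate}
\end{remarks}

Theorem \ref{res:main} will be deduced from the following form of the Avila--Krikorian dichotomy, in which $L$ need not vanish on the whole spectrum.

\begin{theorem}\label{res:dichotomy}
Let $\omega$ be Diophantine, $V$ smooth and $I$ an open interval. Assume that, for some $C,\gamma>0$, one of the following bounds holds for all $E\in I$, $\te\in\mT^d$ and $n\ge2$:
\begin{enumerate}
\item[(i)] $|N_n(E,\te)-nN(E)|\le C\log n$;
\item[(ii)] $\|A_n(E,\te)\|\le Cn^\gamma e^{nL(E)}$.
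\end{enumerate}
Then, for almost every $E\in I$, either $L(E)>0$ or the cocycle is reducible to a constant rotation by a smooth conjugation, which is analytic if $V$ is analytic.
\end{theorem}

We do not obtain the dichotomy without a hypothesis of this kind.

Our first application reverses the route of \cite{puig}, which goes from localization to reducibility. If $V_k$ are the Fourier coefficients of $V$, the \emph{dual operators} on $l^2(\mZ^d)$ are
\[
(\hat H_\xi\phi)_k=\sum_{j\in\mZ^d}V_j\phi_{k-j}+2\cos2\pi(\xi+\langle k,\omega\rangle)\,\phi_k,\qquad \xi\in\mT.
\]

\begin{corollary}\label{res:dual}
Let $\omega$ be Diophantine and $V$ real analytic. Assume that $N$ is H\"older continuous and that $H_\te$ has purely absolutely continuous spectrum for almost every $\te$. Then, for almost every $\xi$, the operator $\hat H_\xi$ has an orthonormal basis of exponentially decaying eigenvectors.
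\end{corollary}

The method also applies to a single cocycle. Let us call a unitary matrix $Q$ \emph{Diophantine with respect to $\omega$} if there are $c',\sigma>0$ such that any two distinct eigenvalues satisfy
\[
|\lambda-\lambda'e^{2\pi\ii\langle k,\omega\rangle}|\ge c'(1+|k|)^{-\sigma},\qquad k\in\mZ^d.
\]

\begin{theorem}\label{res:rigidity}
Let $\omega$ be Diophantine and $A:\mT^d\to GL(m,\mC)$ smooth. If (\ref{eq:conj}) holds with $B$ continuous and $Q$ unitary and Diophantine with respect to $\omega$, then $B$ is smooth. If $A$ is analytic, so is $B$.
\end{theorem}

Rigidity theorems of this type were known close to constants, and globally for $d=1$ through renormalization; see Krikorian \cite{krikorian}, Hou \& Popov \cite{hou-popov} and Karaliolios \cite{karaliolios}. The last two papers allow measurable conjugations, which we do not treat.

Eliasson's theorem also identifies reducible energies: for small potentials it is enough that the rotation number be Diophantine. For large potentials this is false, and our last result gives the missing condition.

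\begin{theorem}\label{res:single}
Let $V$ be smooth (resp.\ analytic) and let $E$ be such that $(\omega,N(E))\in\mR^{d+1}$ is Diophantine. The following are equivalent:
\begin{enumerate}
\item[(a)] $\sup_n|N_n(E,\te)-nN(E)|<\infty$ for some $\te$;
\item[(b)] $A(E,\cdot)$ is reducible by a continuous conjugation $\mT^d\to SL(2,\mR)$;
\item[(c)] $A(E,\cdot)$ is reducible by a smooth (resp.\ analytic) such conjugation.
\end{enumerate}
\end{theorem}

Let us describe the idea. We follow the logarithm of the Green's function at $E+\ii s$ as $s\to0$. It solves a closed differential equation in $s$. In the equation for its derivatives of order $r$ in $\te$, the linear term has a coefficient bounded independently of $r$. The nonlinear terms are small, by interpolation, at those scales where the Green's function fluctuates little with $\te$. Using Kotani theory we show that this is the case at most scales. Hence the derivatives of all orders grow at most like one fixed power of $1/s$. A second interpolation shows that they grow more slowly than any power, which is enough to overcome the small divisors. Convexity inequalities play a related role in the work of Herman \cite{herman} and Yoccoz \cite{yoccoz} on circle diffeomorphisms.

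Section \ref{sec:prelim} collects the tools. Theorems \ref{res:main} and \ref{res:dichotomy} are proved in Section \ref{sec:proof}, and the other results in Section \ref{sec:applications}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Some analytic tools}

For a function $\phi$ on $\mT^d$ we write $[\phi]$ for its average, $\|\phi\|_r$ for its $C^r$ norm and $\osc\phi=\sup|\phi(\te)-\phi(\te')|$. The largest modulus of a partial derivative of order $j$ is denoted by $|D^j\phi|$. We will use the interpolation inequality
\begin{equation}\label{eq:interp}
\|D^j\phi\|_0\le C_r(\osc\phi)^{1-j/r}\|D^r\phi\|_0^{j/r},\qquad 0<j<r.
\end{equation}

Since $\omega$ is Diophantine, there is an integer $\nu$ with two standard properties. The equation $v(\te+\omega)-v(\te)=\phi(\te)-[\phi]$ has a unique solution of zero average, and $\|v\|_j\le C_j\|\phi\|_{j+\nu}$. Also, the points $n\omega$ with $1\le n\le C\pet^{-\nu}$ are $\pet$-dense in $\mT^d$.

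For $z=E+\ii s$ with $s>0$, let $dP_z(t)=s\,dt/(\pi|t-z|^2)$ be the Poisson measure and $P[\phi](z)=\int\phi\,dP_z$. Then
\begin{equation}\label{eq:grad}
s\,|\nabla P[\phi](z)|\le P[|\phi|](z).
\end{equation}
A \emph{Herglotz function} $h$ is a holomorphic self-map of the upper half-plane. Since $0<\Im\log h<\pi$, the function $\log h$ is the Poisson integral of its boundary values, and
\begin{equation}\label{eq:L2}
\big\|\log|h|-\log|h(z)|\big\|_{L^2(P_z)}\le\pi .
\end{equation}
To localize in the energy we use a special case of a theorem of Domar \cite{domar}.

\begin{lemma}\label{res:domar}
Let $\phi\ge0$ be subharmonic in an open set $\Omega\subset\mC$, with $\phi(\zeta)\le K|\Im\zeta|^{-q}$. On each compact subset of $\Omega$ one has $\phi\le CK$, where $C$ depends only on $q$ and on the two sets.
\end{lemma}

\subsection{The Green's function}\label{sec:green}

We refer to \cite{damanik-fillman} for the standard facts in this section and the next one. For $\Im z=s>0$, let $\psi_\pm$ be the solutions of $H_\te\psi=z\psi$ which are square summable at $\pm\infty$. The Green's function is
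\[
G(i,j)=\langle\delta_i,(H_\te-z)^{-1}\delta_j\rangle=\frac{\psi_-(i)\psi_+(j)}{W},\qquad i\le j,
\]
where $W$ is the Wronskian, and $G(j,i)=G(i,j)$. We write $g=G(0,0)$ and $g_i=G(i,i)=g(z,\te+i\omega)$. Both $g$ and $m_+=-\psi_+(1)/\psi_+(0)$ are Herglotz functions, $\Im(-1/m_+)\ge s$, and
\begin{equation}\label{eq:ward}
\Im g_j=s\sum_{i\in\mZ}|G(j,i)|^2,\qquad
|\psi_+(0)|^2\Im m_+=s\sum_{i\ge1}|\psi_+(i)|^2 .
\end{equation}
Let $\Lambda=\log(-m_+)$, with the principal branch, and $w=[\Lambda]$. The Thouless formula gives
\[
w(z)=-\int\log(z-t)\,dN(t),\qquad \Re w=-L,\qquad w'=[g].
\]
In particular $L(t+\ii s)$ increases with $s\ge0$, and $L$ is the Poisson integral of its values on $\mR$.

Our main objects are, for $n\ge0$, a logarithm of $G(0,n)$ and a normalized version of its square:
\[
\Gamma_n=\log g+\sum_{j=0}^{n-1}\Lambda(z,\te+j\omega),\qquad
R_n=\frac{G(0,n)^2}{g_0g_n}=\frac{\psi_+(n)\psi_-(0)}{\psi_+(0)\psi_-(n)}.
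\]
Their fluctuations are measured by
\begin{equation}\label{eq:F}
F_n=2\Gamma_n-\log g_0-\log g_n-2nw,\qquad f_n=-\Re F_n=-\log|R_n|-2nL .
\end{equation}
The function $f_n$ is the Poisson integral of its boundary values.

Let $v$ be the solution of zero average of
\begin{equation}\label{eq:v}
v(z,\te+\omega)-v(z,\te)=\Lambda(z,\te)-w(z).
\end{equation}
For $z$ in a bounded set, $|g|$ and $|m_+|$ are at most $1/s$, while $\Im g$ and $\Im m_+$ are at least $cs$. By the resolvent identity, each of their derivatives in $\te$ is bounded by a power of $1/s$. Hence, for some $q\ge1$ and with $U=2v-\log g$,
\begin{equation}\label{eq:U}
F_n=U(z,\te+n\omega)-U(z,\te),\qquad \|U\|_1+\|v\|_1\le Cs^{-q}.
\end{equation}

Finally, let $\Delta_n(z,\te)$ be the determinant of $z-H_\te$ restricted to $[1,n]$. Its zeros are real, so $|\Delta_n(t+\ii s)|$ increases with $s$. Up to signs and translations of $\te$, the entries of $A_n$ are $\Delta_n$, $\Delta_{n-1}$ and $\Delta_{n-2}$. Solving the equation backwards gives
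\begin{equation}\label{eq:back}
\frac{\psi_+(0)}{\psi_+(n)}=\Delta_n+m_+(z,\te+n\omega)\Delta_{n-1}.
\end{equation}
Since $\Delta_n/\Delta_{n-1}$ is a Herglotz function and $\Im(-1/m_+)\ge s$, dividing by $m_+\Delta_n$ gives the first of the bounds
\begin{equation}\label{eq:Dbound}
|\Delta_n|\le\frac1s\left|\frac{\psi_+(0)}{\psi_+(n+1)}\right|,\qquad
\log\|A_n(z,\te)\|\le nL(z)+Cs^{-q}.
\end{equation}
The second follows from the first, (\ref{eq:v}) and (\ref{eq:U}). Writing the Dirichlet solution in the basis $\psi_\pm$ we get $\Delta_{n-1}^2=g_0g_n(R_n+R_n^{-1}-2)$. Therefore, with an absolute error,
\begin{equation}\label{eq:RD}
\big|\log|R_n|\big|=\log^+\left|\frac{\Delta_{n-1}^2}{g_0g_n}\right|+O(1).
\end{equation}

\subsection{Kotani theory}\label{sec:kotani}

Let $Z=\{E\in\mR:L(E)=0\}$. We use Kotani's theorem in the following form \cite{simon}.

\begin{theorem}\label{res:kotani}
For almost every $(t,\te)\in Z\times\mT^d$, the boundary values at $t$ of $\psi_+(1)/\psi_+(0)$ and $\psi_-(1)/\psi_-(0)$ are nonreal and complex conjugate.
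\end{theorem}

Thus, for almost every $\te$, we have $f_n=0$ and $\arg g=\pi/2$ almost everywhere on $Z$. Put $p(z)=P_z(\mR\setminus Z)$. By (\ref{eq:grad}) and continuity in $\te$,
\begin{equation}\label{eq:argg}
\left|\arg g-\frac\pi2\right|\le\frac\pi2\,p(z),\qquad s|\partial_z\log g|\le\frac\pi2\,p(z)\qquad\text{for all }\te .
\end{equation}
We say that $E\in Z$ is \emph{regular} if it is a density point of $Z$ and $[g](E+\ii s)$ has a finite limit as $s\to0$. Almost every point of $Z$ is regular, and at such a point $p(E+\ii s)\to0$.

\section{Proof of Theorem \ref{res:main}}\label{sec:proof}

In Section \ref{sec:holder} we reduce Theorem \ref{res:main} to Theorem \ref{res:dichotomy}. The latter is proved in three steps. We bound the fluctuations of $\Gamma_n$ in Section \ref{sec:fluct} and its derivatives in Section \ref{sec:deriv}, and we pass to the real axis in Section \ref{sec:bloch}. Constants never depend on $n$, on $\te$ or on the scale.

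\subsection{From H\"older continuity to polynomial growth}\label{sec:holder}

\begin{lemma}\label{res:growth}
Under the hypotheses of Theorem \ref{res:main}, condition (ii) of Theorem \ref{res:dichotomy} holds on every compact subinterval of $I$.
\end{lemma}

\Proof Let $I'\subset I$ be a compact interval and $E\in\Sigma\cap I'$. By the Thouless formula, $L(E+\ii\eta)\le C\eta^\kappa$ for some $\kappa>0$ and all $\eta\le1$, uniformly in $E$. At $z=E+\ii\eta$ the function
\[
\log\left|\frac{\psi_+(0)}{\psi_+(j+1)}\right|+\frac12\log\frac{\Im m_+(z,\te)}{\Im m_+(z,\te+(j+1)\omega)}
\]
is nonnegative by (\ref{eq:ward}), and its average is $(j+1)L(z)$. By Markov's inequality and (\ref{eq:Dbound}), for each $j\le n$,
\begin{equation}\label{eq:markov}
|\Delta_j(E,\te)|\le|\Delta_j(z,\te)|\le C_1\eta^{-2}
\end{equation}
outside a set of phases of measure at most $Cn\eta^\kappa$.

Let $S=\max_{j\le n}\|A_j(E,\cdot)\|_0$, which we may assume large, and choose $j\le n$ with $\|\Delta_j(E,\cdot)\|_0\ge S/2$. Given $\delta>0$, we can approximate $V$ within $1/(2nS^2)$ by a trigonometric polynomial of degree $K\le C_\delta(nS)^\delta$. This changes the iterates up to time $n$ by at most $1$, and turns $\Delta_j$ into a trigonometric polynomial of degree at most $nK$. By Bernstein's inequality, $|\Delta_j(E,\te)|\ge S/4$ on a ball of radius $c/(nK)$. Taking $C_1\eta^{-2}=S/5$ in (\ref{eq:markov}) we get
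\[
(nK)^{-d}\le CnS^{-\kappa/2}.
\]
With $\delta=\kappa/(4d)$ this gives $S\le C_2n^\gamma$, uniformly on $\Sigma\cap I'$.

Now consider
\begin{equation}\label{eq:phi}
\phi(\zeta)=\big(\log\|A_n(\zeta,\te)\|-nL(\zeta)-\log(C_2n^\gamma)\big)^+
\end{equation}
for $\Re\zeta$ in the interior of $I'$ and $|\Im\zeta|<1$. This function is subharmonic off $\Sigma$. It vanishes on $\Sigma$ and is continuous there, because $L\ge0$. So it is subharmonic. By (\ref{eq:Dbound}) and Lemma \ref{res:domar} it is bounded on compact subsets, uniformly in $n$ and $\te$.\QED

\subsection{Fluctuations near a typical energy}\label{sec:fluct}

From now on we assume (i) or (ii). We first put both conditions in the same form.

\begin{lemma}\label{res:average}
Let $I_0\subset I$ be a compact interval. For almost every $\te$, every $n\ge1$ and every interval $J\subset I_0$ with $|J\cap Z|\ge|J|/2$,
\[
\frac1{|J|}\int_J|f_n(t,\te)|\,dt\le C\log\left(2+n+\frac1{|J|}\right).
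\]
\end{lemma}

\Proof Let $I'\subset I$ be a compact interval with $I_0$ in its interior.

Assume (i). By (\ref{eq:back}), $\psi_+(0)/\psi_+(n)$ is $\Delta_n$ times a quotient of two Herglotz functions. Therefore
\[
\Im F_n(t+\ii0,\te)=2\pi\big(N_n(t,\te)-nN(t)\big)+O(1),
\]
which is $O(\log(2+n))$ on $I'$. Let
\[
\tilde F(\zeta)=\frac1\pi\int_{I'}\frac{\Im F_n(t+\ii0,\te)}{t-\zeta}\,dt .
\]
The Hilbert transform maps $L^\infty$ to {\sc bmo}, so $\Re\tilde F$ has {\sc bmo} norm $O(\log(2+n))$ on $\mR$. The difference $F_n-\tilde F$ extends by reflection across the interior of $I'$. By (\ref{eq:U}) and Lemma \ref{res:domar}, it is $O(\log(2+n))$ on $I_0$. Thus the mean oscillation of $f_n$ on $J$ is $O(\log(2+n))$. The claim follows because $f_n$ vanishes on half of $J$.

Assume (ii). Define $\phi$ by (\ref{eq:phi}) in the upper half-plane, with the constants of (ii), and by $0$ elsewhere. Since $L(t+\ii\eta)\ge L(t)$, it is continuous across $I'$, hence subharmonic, and again it is uniformly bounded on compact subsets. By (\ref{eq:RD}),
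\begin{equation}\label{eq:fupper}
f_n\le2\log\|A_n\|-2nL+\big|\log|g_0g_n|\big|+C .
\end{equation}
So $f_n(\zeta,\te)\le C\log((2+n)/\eta)$ for all $n$ and $\te$ when $\Re\zeta\in I_0$ and $\Im\zeta=\eta\le1/2$. The points $n\omega$ with $n\le C\eta^{-q\nu}$ are $\eta^q$-dense. Hence (\ref{eq:U}) gives $\osc\Re U\le C\log(1/\eta)$, and so
\[
|f_n(\zeta,\te)|\le C\log(1/\eta)\qquad\text{for all $n$ and $\te$.}
\]

Suppose now that also $\eta\le1/n$, and integrate the positive part of (\ref{eq:fupper}) against $P_\zeta$. On $I'$ we use (ii). Outside $I'$ we use $\log\|A_n\|\le Cn\log(2+|t|)$, which contributes $O(n\eta)$. For the terms with $g$ we use (\ref{eq:L2}). This gives $P[f_n^+](\zeta)\le C\log(1/\eta)$, and therefore
\[
P[|f_n|](\zeta)=2P[f_n^+](\zeta)-f_n(\zeta)\le C\log(1/\eta).
\]
This bounds the mean of $|f_n|$ on any subinterval of $I_0$ of length $\eta$. To finish, divide $J$ into equal intervals of length comparable to $\min(|J|,1/(2n))$.\QED

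The next proposition turns this logarithmic bound into a small one at most scales. We write $s_k=2^{-k}$ and, once $E$ is fixed,
\[
y_n(s,\te)=s\,\partial_z\Gamma_n(E+\ii s,\te).
\]

\begin{proposition}\label{res:fluct}
Almost every $E\in Z\cap I$ has the following property. For every $\delta>0$ there are numbers $\pet_k\ge0$ with $\sum_{l\le k}\pet_l=o(k)$ such that, for all large $k$,
\begin{equation}\label{eq:fluct}
\osc y_n(s,\cdot)\le\pet_k(1+ns)^\delta,\qquad n\ge0,\quad s_{k+1}\le s\le s_k .
\end{equation}
\end{proposition}

\Proof It is enough to fix $\delta\le1/2$ and to prove the statement with exponent $2\delta$. Let $c_0\le1/2$ be a small absolute constant, chosen below.

\emph{Choice of the energies.} Let $I_0\subset I$ be a compact interval with rational endpoints and $|I_0\setminus Z|\le c_0|I_0|$, and let $I_1$ be its middle half. Among the intervals obtained from $I_0$ by repeated bisection, let $\mathcal J$ be the family of maximal ones with $|J\setminus Z|>c_0|J|$. They are disjoint, and the parent of each one satisfies the hypothesis of Lemma \ref{res:average}.

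For every density point $E$ of $Z$ in $I$, a small enough $I_0$ can be chosen so that $E$ is interior to $I_1$ and lies in none of the concentric triples $3J$, $J\in\mathcal J$. There are countably many $I_0$, so we fix one and consider only regular energies $E$ with these two properties. Put
\[
X_k(E)=\sum_{J\in\mathcal J}\min\big(1,(|J|/s_k)^\delta\big)\,P_{E+\ii s_k}(J).
\]
Since $\int_{\mR\setminus3J}P_{E+\ii s}(J)\,dE\le C\min(|J|,s)$, the integral of $\sum_kX_k$ over our energies is at most $C_\delta\sum|J|<\infty$. We may therefore assume that $\sum_kX_k(E)<\infty$. By Kronecker's lemma,
\begin{equation}\label{eq:kronecker}
\sum_{l\le k}lX_l=o(k).
\end{equation}

\emph{Distant energies.} Fix $n\ge1$ and a phase $\te$ for which Lemma \ref{res:average} holds and $f_n=0$ almost everywhere on $Z$. Let
\[
u=P[|f_n|\chi_{I_0}],\qquad h=f_n-P[f_n\chi_{I_0}].
\]
The function $h$ extends as an odd harmonic function across the interior of $I_0$. By (\ref{eq:U}) and Lemma \ref{res:average} with $J=I_0$, we have $|h(\zeta)|\le C\log(2+n)|\Im\zeta|^{-q}$ for bounded $\zeta$. By Lemma \ref{res:domar},
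\begin{equation}\label{eq:far}
|\nabla h|\le C\log(2+n)\qquad\text{in a fixed neighbourhood of }I_1.
\end{equation}

\emph{Nearby energies.} Let $s=s_k$ be small and $z=E+\ii s$. Let $\eta\le\min(s,1/n)$ be of the form $2^{-j}|I_0|$. We estimate $u(z)=\int_{I_0}|f_n|\,dP_z$ by covering $I_0$ with three sets.

The set $I_0\setminus I_1$ contributes at most $Cs\log(2+n)$.

Next take the intervals $J\in\mathcal J$ with $|J|\ge\eta$. The density of $P_z$ varies by a bounded factor on each of them, because $E\notin3J$. By Lemma \ref{res:average}, applied to their parents, they contribute at most
\[
C\log(1/\eta)\sum_{|J|\ge\eta}P_z(J)\le C\log(1/\eta)\,(s/\eta)^\delta X_k .
\]

What remains is a union of bisection intervals $J\subset I_1$ of length $\eta$ with $|J\setminus Z|\le c_0|J|$, and only $J\setminus Z$ contributes. By (\ref{eq:RD}) and the monotonicity of $|\Delta_{n-1}|$,
\[
\big|\log|R_n(t)|\big|\le\big|\log|R_n(t+\ii\eta)|\big|+e(t)+C,\qquad
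e(t)=\left|\log\left|\frac{(g_0g_n)(t+\ii\eta)}{(g_0g_n)(t)}\right|\right| .
\]
The norm of $e$ in $L^2(P_z)$ is bounded. This follows from (\ref{eq:L2}), applied to $g$ and $g(\cdot+\ii\eta)$, and from (\ref{eq:argg}). By (\ref{eq:far}), $|h(t+\ii\eta)|\le C\eta\log(2+n)\le C$ on $I_1$. Hence
\[
|f_n(t)|\le u(t+\ii\eta)+4nL(t+\ii\eta)+e(t)+C,\qquad t\in I_1 .
\]
The integral of $e+C$ over $\mR\setminus Z$ is at most $C\sqrt{p(z)}$. By Harnack's inequality, $u(t+\ii\eta)$, $L(t+\ii\eta)$ and the density of $P_z$ vary on each $J$ by at most an absolute factor. So the other two terms contribute at most
\[
C_0c_0\int_Z\big(u(t+\ii\eta)+4nL(t+\ii\eta)\big)\,dP_z(t),
\]
with $C_0$ absolute. Here $\int u(t+\ii\eta)\,dP_z=u(z+\ii\eta)\le2u(z)$. Also, since $L=0$ on $Z$ and $E$ is regular,
\[
\int_ZL(t+\ii\eta)\,dP_z\le\int_\mR\big(L(t+\ii\eta)-L(t)\big)\,dP_z=L(z+\ii\eta)-L(z)\le C\eta .
\]
We choose $c_0$ with $C_0c_0\le1/4$. The term with $u(z)$ is then absorbed, and
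\begin{equation}\label{eq:ubound}
u(z)\le C\Big(\sqrt{p(z)}+n\eta+s\log(2+n)+\log(1/\eta)(s/\eta)^\delta X_k\Big).
\end{equation}

\emph{Conclusion.} Let $\lambda_k=\min(1,\sqrt{kX_k}+1/k)$ and take the largest admissible $\eta\le\lambda_ks/(1+ns)$. Since $\log(1/\eta)\le Ck(s/\eta)^\delta$, the right-hand side of (\ref{eq:ubound}) is at most $\pet_k(1+ns)^{2\delta}$, where
\[
\pet_k=C\Big(\sqrt{p(E+\ii s_k)}+kX_k+\sqrt{kX_k}+1/k\Big).
\]
By (\ref{eq:kronecker}) and the Cauchy--Schwarz inequality, $\sum_{l\le k}\pet_l=o(k)$.

By Harnack's inequality, $u$ and $p$ change by at most a factor $2$ when $s$ varies in $[s_{k+1},s_k]$. There, (\ref{eq:grad}) and (\ref{eq:far}) give
\[
s|\partial_zF_n|=s|\nabla f_n|\le C\pet_k(1+ns)^{2\delta}.
\]
This holds for almost every $\te$, hence for all $\te$ by continuity, and it is trivial for $n=0$. The proposition follows from (\ref{eq:F}) and (\ref{eq:argg}).\QED

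\subsection{Growth of the derivatives}\label{sec:deriv}

Differentiating the resolvent gives $\partial_zG(0,n)=\sum_iG(0,i)G(i,n)$. By the product form of $G$ this reads
\begin{equation}\label{eq:ode}
\partial_z\Gamma_n=\sum_{i\in\mZ}\frac{G(i,i^*)^2}{g_{i^*}},
\end{equation}
where $i^*$ is the point of $[0,n]$ closest to $i$. Each term is the exponential of
\begin{equation}\label{eq:exponent}
2\Gamma_{|i-i^*|}\big(z,\te+\min(i,i^*)\omega\big)-\Gamma_0(z,\te+i^*\omega),
\end{equation}
so (\ref{eq:ode}) is a closed system for the $\Gamma_n$. By (\ref{eq:ward}),
\begin{equation}\label{eq:yn}
\Big|y_n-s\sum_{i=0}^ng_i\Big|\le2,\qquad |y_0|\le1 .
\end{equation}
For $z=E+\ii s$ with $0<s\le1$ we measure the derivatives in $\te$ by
\[
\ell_n=1+s\sum_{i=0}^n(1+|g_i|),\qquad
M_j(s)=\sup_{n,\te}\frac{|D^j\Gamma_n|}{\ell_n},\qquad
\mu_r(s)=\max_{1\le j<r}M_j(s)^{1/j},
\]
with $\mu_1=0$. The $M_j$ are locally bounded for $s>0$.

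\begin{lemma}\label{res:tame}
There is an absolute constant $C_0$ such that, for every $r\ge1$,
\[
|D^ry_n|\le\ell_n\big(C_0M_r+C_r\mu_r^r\big).
\]
Moreover, $L(E+\ii s)\ge s/8$.
\end{lemma}

\Proof We first show that
\begin{equation}\label{eq:moments}
\frac s{|g_0|}\sum_{i\ge0}|G(0,i)|^2\,\ell_i^{\,r}\le C_r,
\end{equation}
with $C_r$ depending only on $r$. Let $a_i=s|g_i|\le1$ and
\[
t_j=\frac s{|g_0|}\sum_{i\ge j}|G(0,i)|^2=\sum_{i\ge j}a_i|R_i| .
\]
Since $R_i/R_j=G(j,i)^2/(g_jg_i)$ for $i\ge j$, identity (\ref{eq:ward}) gives $t_j\le|R_j|$. Hence $t_{j+1}=t_j-a_j|R_j|\le(1-a_j)t_j$, and $t_j\le\exp(-\sum_{i<j}a_i)$.

For a second bound we use the argument of Combes \& Thomas \cite{combes-thomas}. Let $x=(H_\te-z)^{-1}\delta_0$ and let $b$ be the multiplication by $\min(e^{s|i|/8},K)$. Then
\[
bx=x+(H_\te-z)^{-1}(H_\te b-bH_\te)x,\qquad \|(H_\te b-bH_\te)b^{-1}\|\le s/2,
\]
so $\|bx\|\le2\|x\|$. Letting $K\to\infty$ gives $L\ge s/8$ and $t_j\le4e^{-sj/4}$. Together the two bounds give $t_j\le Ce^{-c\ell_j}$ with absolute constants, which implies (\ref{eq:moments}). The same holds for sums to the left.

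Now let $\phi$ be the exponent (\ref{eq:exponent}) and $\ell$ the weight of the interval between $i$ and $i^*$. Then $|D^j\phi|\le3\ell M_j$, and so
\[
|D^re^\phi|\le|e^\phi|\big(3\ell M_r+C_r\ell^r\mu_r^r\big).
\]
Multiply by $s$ and sum over $i$. For $0\le i\le n$ we have $\ell\le3$ and $\sum s|e^\phi|\le\ell_n$. For the other $i$ we use (\ref{eq:moments}). The coefficient of $M_r$ involves only the first moment, so it is absolute.\QED

Let us call a family of smooth functions $\phi(s,\cdot)$ \emph{subpolynomial} if $\|\phi(s,\cdot)\|_j=O(s^{-\delta})$ as $s\to0$, for every $j$ and every $\delta>0$.

\begin{proposition}\label{res:subpoly}
Let $E$ be regular and satisfy the conclusion of Proposition \ref{res:fluct}. Then, at $z=E+\ii s$, the functions $e^{\pm v}$ and $e^{\pm\Lambda}$ are subpolynomial.
\end{proposition}

\Proof Fix $r\ge2$ and take the numbers $\pet_k$ given by $\delta=1/r$. Below, $C_0$ denotes absolute constants, while $C_r$ may also depend on $V$, $\omega$ and $E$. Choose $k_0$ so that (\ref{eq:fluct}) holds and, by (\ref{eq:argg}), $|g|\le2\Im g$ for $s\le s_{k_0}$. Let
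\[
b_k=\sup\big\{|D^ry_n|/\ell_n:\ n\ge0,\ \te\in\mT^d,\ s_{k+1}\le s\le s_k\big\}.
\]

\emph{One dyadic step.} Since $|y_0|\le1$, the weights $\ell_n$ vary by at most a factor $4$ on $[s_{k+1},s_k]$. We integrate Lemma \ref{res:tame} over this interval and apply Gronwall's inequality, successively for the orders $1,\dots,r$. The orders below $r$ give $\mu_r(s)\le C_r\mu_r(s_k)$. The order $r$ then gives
\begin{equation}\label{eq:step}
M_r(s_{k+1})+b_k\le C_0\big(M_r(s_k)+C_r\mu_r(s_k)^r\big).
\end{equation}

\emph{Lower derivatives.} Let $l\ge k_0$ and $s_{l+1}\le s\le s_l$. By (\ref{eq:yn}) and regularity, $|[y_n]|\le C(1+ns)$. So (\ref{eq:fluct}) gives $|y_n|\le C(1+\pet_l)(1+ns)$. Using (\ref{eq:yn}) again and $|g|\le2\Im g$, we get
\[
\ell_n\le C(1+\pet_l)(1+ns).
\]
For $0<j<r$, inequality (\ref{eq:interp}) now yields
\[
\|D^jy_n\|_0\le C_r\big(\pet_l(1+ns)^{1/r}\big)^{1-j/r}\big((1+\pet_l)(1+ns)b_l\big)^{j/r}.
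\]
The total exponent of $1+ns$ is at most $\min(1,2j/r)$, and $1+ns\le2^{k-l}(1+ns_k)$ for $k>l$. Therefore
\[
\|D^jy_n\|_0\le C_r(1+ns_k)\big(4^{k-l}\tilde\pet_lb_l\big)^{j/r},\qquad
\tilde\pet_l=(\pet_l^{1/r}+\pet_l^r)(1+\pet_l).
\]
We integrate this against $ds/s$ from $s_k$ to $s_{k_0}$. At $s_{k_0}$ the derivatives $D^j\Gamma_n$ are bounded uniformly in $n$, by (\ref{eq:v}). At $s_k$ we have $\ell_n\ge1+ns_k$. So, if
\[
S_k=1+\sum_{k_0\le l<k}8^{k-l}\tilde\pet_lb_l,
\]
we obtain
\[
M_j(s_k)\le C_r+C_r\sum_{l<k}2^{-(k-l)j/r}S_k^{j/r},\qquad\text{and hence}\qquad \mu_r(s_k)^r\le C_rS_k .
\]

\emph{Iteration.} Put $T_k=M_r(s_k)+C_rS_k$, with $C_r$ so large that the right-hand side of (\ref{eq:step}) is at most $C_0T_k$. Since $S_{k+1}\le8S_k+8\tilde\pet_kb_k$,
\[
T_{k+1}\le(C_0+8+C_r'\tilde\pet_k)\,T_k .
\]
For each $\kappa>0$ we have $\log(1+C_r'\tilde\pet_l)\le\kappa+C_{r,\kappa}\pet_l$. So the sum of these logarithms up to $k$ is $o(k)$, and $T_k=O((C_0+9)^k)$. Thus there is an exponent $\beta$, \emph{independent of $r$}, such that
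\[
\|D^ry_0\|_0+\|D^ry_1\|_0\le C_rs^{-\beta}.
\]
As $y_0$ and $y_1$ are bounded, letting $r\to\infty$ in (\ref{eq:interp}) shows that they are subpolynomial. Hence so are $\Lambda=\Gamma_1-\Gamma_0$, $v$ and $y=s\,\partial_zv$.

\emph{The exponentials.} By (\ref{eq:v}),
\[
y(\te+n\omega)-y(\te)=y_n-y_0-[y_n-y_0],
\]
which is at most $4\pet_k$ in modulus for $n\le1/s$ and $s_{k+1}\le s\le s_k$. The function $y$ has zero average, so it is the coboundary of a subpolynomial function. The mean of $y(\te+n\omega)$ over $0\le n\le1/s$ is therefore $O(s^{1/2})$. Hence $\|y\|_0\le4\pet_k+Cs^{1/2}$ and, integrating, $\|v\|_0=o(\log(1/s))$. So $e^{\pm v}$ is subpolynomial. Since $w$ is bounded, (\ref{eq:v}) gives the same for $e^{\pm\Lambda}$.\QED

\subsection{Bloch waves and reducibility}\label{sec:bloch}

At almost every $E\in Z$ we have $\pi N'(E)=\lim_{s\to0}L(E+\ii s)/s\ge1/8$, a weak form of an inequality of Deift \& Simon \cite{deift-simon}. So the preimage under $N$ of a null set meets $Z$ in a null set. Therefore almost every $E\in Z\cap I$ satisfies the hypotheses of Proposition \ref{res:subpoly} and also, for some $c',\sigma>0$,
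\begin{equation}\label{eq:dioN}
|1-e^{2\pi\ii(N(E)+\langle k,\omega\rangle)}|\ge c'(1+|k|)^{-\sigma},\qquad k\in\mZ^d .
\end{equation}
Fix such an $E$. By regularity, $w(E+\ii s)=w_0+O(s)$, where $w_0=\ii\pi(N(E)-1)$.

The identity $\partial_zm_+=\sum_{n\ge1}\psi_+(n)^2/\psi_+(0)^2$ can be written as
\[
\partial_z\Lambda(\te)=-e^{-\Lambda(\te)-2v(\te)}\sum_{n\ge1}e^{2nw}e^{2v(\te+n\omega)} .
\]
The sum multiplies the $k$th Fourier coefficient of $e^{2v}$ by $q_k/(1-q_k)$, where $q_k=e^{2w+2\pi\ii\langle k,\omega\rangle}$. Since $|q_k|\le e^{-s/4}$, condition (\ref{eq:dioN}) gives
\[
|1-q_k|\ge\max\big(s/8,\ c'(1+|k|)^{-\sigma}-Cs\big)\ge c''(1+|k|)^{-\sigma},
\]
uniformly in $s$. By Proposition \ref{res:subpoly}, $\partial_z\Lambda$ is subpolynomial. In particular all its $C^j$ norms are integrable at $s=0$. So $\Lambda$ and $v$ converge in $C^\infty$ as $s\to0$. If $v_0$ is the limit of $v$, then
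\begin{equation}\label{eq:bloch}
x_n=e^{nw_0}e^{v_0(\te+n\omega)}
\end{equation}
is a smooth Bloch wave at the energy $E$.

We pass to reducibility as in \cite{puig}. The vector $b(\te)=(e^{v_0(\te)},e^{-w_0+v_0(\te-\omega)})^T$ satisfies $A(E,\te)b(\te)=e^{w_0}b(\te+\omega)$, so $\det(b,\bar b)$ is constant. If it were zero, then $\bar b=hb$ for a continuous, nonvanishing $h$ with $h(\te+\omega)=e^{2w_0}h(\te)$, and this contradicts (\ref{eq:dioN}). Thus a constant multiple of $(\Re b,\pm\Im b)$ is a smooth $SL(2,\mR)$-valued conjugation to a rotation. By (\ref{eq:dioN}), this rotation is Diophantine with respect to $\omega$.

This proves Theorem \ref{res:dichotomy} for smooth potentials. The analytic case follows from the next lemma, whose proof is a classical Newton iteration.

\begin{lemma}\label{res:analytic}
Let $A:\mT^d\to GL(m,\mC)$ be analytic. If (\ref{eq:conj}) holds with $B$ smooth and $Q$ unitary and Diophantine with respect to $\omega$, then $B$ is analytic.
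\end{lemma}

\Proof Let $|\cdot|_\rho$ be the supremum norm on $|\Im\te|<\rho$, and let $B_K$ be the Fourier truncation of $B$ at order $K$. For large $K$ the function
\[
F=B_K(\cdot+\omega)^{-1}AB_K-Q
\]
satisfies $|F|_{1/K}\le C$, and $\|F\|_0=O(K^{-j})$ for every $j$. By the three lines theorem, $|F|_{1/(2K)}=O(K^{-j})$ for every $j$. Moreover $X=B_K^{-1}B$ is uniformly close to the identity, and $(Q+F)X=X(\cdot+\omega)Q$.

Let $\Pi$ be the average over $\mT^d$ followed by the orthogonal projection onto the matrices commuting with $Q$. Suppose that $|F|_\rho\le\pet$. By the Diophantine conditions, the equation
\[
Y(\te+\omega)Q-QY(\te)=F(\te)-\Pi F
\]
has a solution with $|Y|_{\rho-h}\le Ch^{-a}\pet$, for a fixed $a$. If this is small, conjugation by $\mathrm{Id}+Y$ turns $Q+F$ into $Q+\Pi F+F'$, where $|F'|_{\rho-h}\le Ch^{-a}\pet^2$. The new conjugation $X'=(\mathrm{Id}+Y)^{-1}X$ satisfies
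\[
(\Pi F+F')X'=X'(\cdot+\omega)Q-QX' .
\]
Applying $\Pi$ gives $(\Pi F)(\Pi X')=-\Pi(F'X')$. As $X'$ is close to the identity, the whole new error $\Pi F+F'$ is at most $Ch^{-a}\pet^2$.

We start from $\rho=1/(2K)$ and iterate with $h=2^{-j-2}\rho$ at step $j\ge0$. For large $K$ the initial value of $\rho^{-a}\pet$ is as small as we wish. So the errors tend to zero and the sum of the norms of the $Y$'s is small. The product of the conjugations converges on $|\Im\te|<\rho/2$, and the $X$'s stay close to the identity. Their limit satisfies $QX=X(\cdot+\omega)Q$, so it is constant. Hence $B$ is analytic.\QED

This completes the proof of Theorem \ref{res:dichotomy} and, by Lemma \ref{res:growth}, that of Theorem \ref{res:main}.

\section{Applications}\label{sec:applications}

\subsection{Localization for the dual operators}

We prove Corollary \ref{res:dual}. The passage from reducibility to localization follows \cite{ayz,jk}.

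Under the hypotheses, the measure $dN$ is absolutely continuous and, by the Ishii--Pastur theorem, it is carried by $Z$. Since $N$ is H\"older, $L$ is continuous, so it vanishes on the support $\Sigma$ of $dN$. Thus the analytic Bloch wave (\ref{eq:bloch}) exists for $dN$-almost every $E$. Its exponent is $\xi=(N(E)-1)/2$, and that of its conjugate is $-\xi$. These exponents cover almost all of $\mT$.

Taking Fourier coefficients we obtain, for almost every $\xi$, an exponentially decaying unit eigenvector $\phi^\xi$ of $\hat H_\xi$. It depends measurably on $\xi$, by the construction of $v_0$ as a limit. The eigenvalues for $\xi$ and $\xi'$ are different unless $\xi'=\pm\xi$. Hence, for almost every $\xi$, the vectors
\[
k\mapsto\phi^{\xi+\langle j,\omega\rangle}_{k-j},\qquad j\in\mZ^d,
\]
are orthonormal eigenvectors of $\hat H_\xi$. By Bessel's inequality, $\sum_j|\phi^{\xi+\langle j,\omega\rangle}_{k-j}|^2\le1$ for each $k$. The integral of this sum over $\xi$ equals $1$. So equality holds for almost every $\xi$ and all $k$, and the system is complete.\QED

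\subsection{Continuous conjugations are smooth}

We prove Theorem \ref{res:rigidity}. Here compactness takes the place of Proposition \ref{res:fluct}.

\begin{lemma}\label{res:compact}
If the iterates $A_n$, $n\ge0$, of a smooth cocycle form a relatively compact set in $C^0$, then $\|A_n\|_j=O(n^\delta)$ for every $j$ and every $\delta>0$.
\end{lemma}

\Proof Fix $r\ge2$. Given $\pet>0$, finitely many iterates form an $\pet$-net of the whole family. Applying (\ref{eq:interp}) to the difference between $A_n$ and the closest of them gives
\[
\|D^jA_n\|_0\le C_r\pet^{1-j/r}\|A_n\|_r^{j/r}+C_{r,\pet},\qquad0<j<r .
\]
Let $T_n=\max_{l\le n}\|A_l\|_r$ and $K_0=\sup_n\|A_n\|_0$. Apply Leibniz's rule to $A_{l+l'}=A_l(\cdot+l'\omega)A_{l'}$ with $l,l'\le n$. The two extreme terms contribute at most $2K_0T_n$. For small $\pet$ the others contribute at most $T_n+C_r$. So $T_{2n}\le(2K_0+1)T_n+C_r$, and $T_n\le C_rn^\beta$ with $\beta$ independent of $r$. Now let $r\to\infty$ in (\ref{eq:interp}).\QED

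The lemma applies, because $A_n=B(\cdot+n\omega)Q^nB^{-1}$. We may assume that $Q$ is diagonal, with entries $\lambda_a$, and that $\sigma\ge\tau$. Take a smooth $B_0$ uniformly close to $B$ and put
\[
B_n(\te)=2^{-n}\sum_{j=0}^n\binom njA_j(\te-j\omega)B_0(\te-j\omega)Q^{-j},\qquad X_n=B^{-1}B_n .
\]
Then $X_{n+1}=\frac12(X_n+QX_n(\cdot-\omega)Q^{-1})$. This operation does not increase the uniform norm. It multiplies the $k$th Fourier coefficient of the entry $(a,b)$ by
\[
\tfrac12\big(1+\lambda_a\bar\lambda_be^{-2\pi\ii\langle k,\omega\rangle}\big).
\]
This factor is $1$ if $k=0$ and $\lambda_a=\lambda_b$. Otherwise its modulus is at most $\exp(-c(1+|k|)^{-2\sigma})$.

Approximating $X_0$ by trigonometric polynomials, we see that $X_n$ converges uniformly to a constant matrix. The limit commutes with $Q$ and is close to the identity. After multiplying $B_0$ on the right by its inverse, we have $X_n\to\mathrm{Id}$ and $B_n\to B$ uniformly.

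For large $n$ let $Y_n=B_n^{-1}(B_{n+1}-B_n)$. By Lemma \ref{res:compact}, $\|Y_n\|_r\le C_rn$ for every $r$. Also,
\[
Y_n=(X_{n+1}-X_n)-(X_n-\mathrm{Id})Y_n .
\]
Let $K=n^{1/(2\sigma+1)}$ and let $\mathcal S_K$ be a smooth Fourier cut-off to the frequencies $|k|\le K$. It is bounded on $C^0$ uniformly in $K$, and $\|\phi-\mathcal S_K\phi\|_0\le C_rK^{-r}\|\phi\|_r$. The bound on the factors above gives $\|\mathcal S_K(X_{n+1}-X_n)\|_0\le CK^de^{-cK}$. Therefore
\[
\|Y_n\|_0\le C_rK^{-r}n+CK^de^{-cK}+C\|X_n-\mathrm{Id}\|_0\|Y_n\|_0 .
\]
For large $n$ the last term is absorbed. So $B_{n+1}-B_n$ decays faster than any power of $n$ in $C^0$ and, by (\ref{eq:interp}), in every $C^j$. Hence $B$ is smooth. The analytic case follows from Lemma \ref{res:analytic}.\QED

\subsection{Characterization of the reducible energies}

We prove Theorem \ref{res:single}. Identify the projective line with $\mR/\mZ$. The cocycle acts on $\mT^d\times\mT$ by a skew-product $\Phi$. By Sturm oscillation theory, the fibre maps have continuous lifts whose iterates satisfy, uniformly,
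\[
\Phi^n_\te(x)-x=n-N_n(E,\te)+O(1).
\]
Put $\alpha=1-N(E)$. By the cocycle property, continuity and the density of forward orbits in $\mT^d$, condition (a) is equivalent to
\begin{equation}\label{eq:deviation}
\sup_{n\ge0,\ \te,\ x}|\Phi^n_\te(x)-x-n\alpha|<\infty .
\end{equation}

Clearly (c) implies (b). Assume (b). The action of the Floquet matrix is a circle homeomorphism, so it has bounded deviations from its rotation number. A continuous conjugation preserves this property and changes the rotation number by some $\langle k,\omega\rangle$. This gives (a). It also shows that the Floquet matrix is conjugate to a rotation which is Diophantine with respect to $\omega$, so (c) follows from Theorem \ref{res:rigidity}.

It remains to deduce (b) from (\ref{eq:deviation}). This topological step is essentially contained in \cite{jager-stark,bcjl}, and we include the argument. We use the Gottschalk--Hedlund theorem: over a minimal homeomorphism of a compact space, a continuous function with bounded Birkhoff sums is a continuous coboundary.

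Let $M$ be a minimal set of $\Phi$ and $\tilde M\subset\mT^d\times\mR$ its lift. There is a continuous $\phi$ on $M$ such that $h(\te,x)=x+\phi(\te,x)$ satisfies $h\circ\Phi=h+\alpha$ on $\tilde M$. By minimality,
\[
h(\te,x)=\sup_{n\ge0}\big(\Phi^n_\te(x)-n\alpha\big)+\min_M\phi,
\]
so $h$ is nondecreasing on each fibre. The translation by $(\omega,\alpha)$ is minimal, so $h$ maps each fibre of $\tilde M$ onto $\mR$. Hence $h(\te,\cdot)$ is the distribution function of a nonatomic probability measure on the circle, and this family of measures is invariant.

The measures depend weakly continuously on $\te$. Indeed, since $M$ is closed, the inverse functions converge at every value that has only one preimage. Their conformal barycentres \cite{douady-earle} therefore give a continuous invariant map from $\mT^d$ to the hyperbolic plane. So the cocycle is conjugated, by a continuous map homotopic to a constant, to a cocycle of rotations.

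The latter acts by $x\mapsto x+\varphi(\te)$, with $\varphi$ real and continuous. By (\ref{eq:deviation}), the Birkhoff sums of $\varphi-\alpha$ are bounded. Thus $\varphi-\alpha$ is a continuous coboundary, and a further conjugation by rotations makes the cocycle constant.\QED

\end{document}
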